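\documentclass[11pt]{amsart}
\usepackage{fullpage, amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\h}{\mathfrak{H}}
\newcommand{\kH}{\mathfrak{K}}
\newcommand{\lH}{\mathfrak{L}}
\newcommand{\dens}{\operatorname{dens}}
\newcommand{\dec}{\operatorname{dec}}

\begin{document}

\title[The Stone--Weierstrass problem]{On the Stone--Weierstrass problem \\ and double duals of $C^*$-algebras}
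\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the noncommutative Stone--Weierstrass problem in the separable case: a separable $C^*$-subalgebra that separates the pure states of a $C^*$-algebra $\A$ from each other and from zero is all of $\A$. Equivalently, a countable subset of $\A$ generates $\A^{**}$ as soon as it generates the atomic summand. The proof studies the completely positive extensions of a factor representation as a dynamical system, and its last step uses the recent solution of Connes' bicentralizer problem. We also show that $\dec(\A^{**}) = \dens(\A^*)$ for every infinite-dimensional $C^*$-algebra, answering a question of Hu, Neufang, and Sherman.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns two questions about generating a $C^*$-algebra $\A$: how a generating set can be recognized, and how large it has to be. Our main result is the noncommutative Stone--Weierstrass theorem for separable algebras (Theorem \ref{T:main}). It says that generation by a countable set can be tested in the irreducible representations alone (Corollary \ref{T:gen}). We also prove that when $\A$ is infinite-dimensional, the \textit{decomposability number} $\dec(\A^{**})$, the largest cardinality of an orthogonal family of nonzero projections in $\A^{**}$, equals the norm density character $\dens(\A^*)$ (Theorem \ref{T:HN}). In particular it bounds the number of generators of $\A$.

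Our starting point is Sherman's study of generators and cardinal invariants \cite{Sh}. Its motivating question, the generator problem for von Neumann algebras, has since received a positive answer (\cite{O1}). In treating double duals, Sherman handles abelian algebras by producing generators with the Stone--Weierstrass theorem (\cite[Section 7.2]{Sh}). Whether the same test for generation is valid without commutativity is one of the oldest problems about $C^*$-algebras. Write $P(\A)$ for the set of pure states.

\begin{question} \label{Q:SW} (The Stone--Weierstrass problem)
If a $C^*$-subalgebra $\B \subseteq \A$ separates $P(\A) \cup \{0\}$, must $\B = \A$?
\end{question}

Kaplansky's 1951 paper \cite{K} gives a positive answer for type I algebras (see \cite[Section 11.1]{D}). Glimm obtained the conclusion for every $\A$ by strengthening the hypothesis, replacing $P(\A)$ with its weak* closure (\cite{G}). For separable $\A$, Sakai's method covers nuclear $\B$ (\cite{Sa}), and Anderson and Bunce related the problem to maximal abelian subalgebras of factors (\cite{AB}). This led to the theorem of Longo and Popa that $\B = \A$ if $\A$ is separable and $\B$ separates the \textit{factor} states and zero (\cite{L, P2}). To our knowledge the problem for pure states has remained open for separable algebras. We answer Question \ref{Q:SW} affirmatively whenever $\B$ is separable. We make no claim about nonseparable $\B$.

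The second question was raised by Hu and Neufang (\cite[Remark 6.7(iii)]{HN}) and put in the following form by Sherman.

\begin{question} \label{Q:HN}
Is $\dec(\A^{**}) = \dens(\A^*)$ for every infinite-dimensional $C^*$-algebra $\A$?
\end{question}

Sherman proved the equality when $\A$ is type I or has at most continuum many generators (\cite[Proposition 7.1]{Sh}). We answer both questions by examining the convex set of all extensions of a given state or representation from a subalgebra.

Here is the idea for Question \ref{Q:SW}. Fix a factor representation $\pi$ of $\B$ with infinite multiplicity, and let $\E$ be the set of its completely positive extensions to $\A$. We must show that $\E$ is a point. The unitary group of $\pi(\B)'$ acts on $\E$, and the hypothesis turns out to force every orbit to have dense convex hull. It also prevents any extension from being pure. A category argument then shows that the extensions are \textit{uniformly} impure. Since many disjoint extensions could be assembled into a nearly pure one, $\E$ must be norm separable. This produces a point of weak-to-norm continuity, from which we extract a fixed point of the action. The category argument was suggested by topological dynamics, specifically by irreducible affine flows (\cite{Gl}), the semicontinuity of stabilizers in minimal flows (\cite{GW}), and the boundary approach to $C^*$-simplicity (\cite{KK}).

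Section \ref{S:ext} collects classical facts and reduces the problem to the study of $\E$. Section \ref{S:flow} analyzes the action, and Section \ref{S:disj} proves norm separability. In Section \ref{S:main} we complete the proof and translate it into a statement about generators. The final section, which is independent of the others, answers Question \ref{Q:HN}.

All arguments take place in ZFC. The only recent result we use is the triviality of the bicentralizer for type $\text{III}_1$ factors with separable predual (see \cite{O2}). It enters once, through Theorem \ref{T:masa}.

\section{Extending a representation from a subalgebra} \label{S:ext}

\textit{Until Theorem \ref{T:main} we assume that $\A$ is a separable unital $C^*$-algebra, and that $\B$ is a $C^*$-subalgebra which contains the unit and separates $P(\A)$.} Representations are unital and act on separable Hilbert spaces. We write $\omega_{\xi,\eta} = \langle \, \cdot \, \xi, \eta \rangle$ and $\omega_\xi = \omega_{\xi,\xi}$. The unitary group of a von Neumann algebra $\M$ is $\U(\M)$, and ``masa" stands for maximal abelian *-subalgebra. Nothing in this section is new; compare \cite{AB, Sa} and \cite[Section 11.1]{D}.

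For a representation $\pi$ of $\B$ on $\h$, let
$$\E(\pi) = \{\Phi : \A \to B(\h) \mid \Phi \text{ is completely positive and } \Phi|_\B = \pi\}.$$
This convex set is nonempty (\cite[Theorem 1.2.3]{A}), and it is compact and metrizable in the point-weak operator topology. The group $\U(\pi(\B)')$ acts on it by the affine homeomorphisms $\Phi \mapsto u^*\Phi u$.

A \textit{dilation} of $\Phi \in \E(\pi)$ is a representation $\sigma$ of $\A$ on $\kH$ together with an isometry $V: \h \to \kH$ such that $\Phi = V^*\sigma V$. As $\Phi$ is multiplicative on $\B$, we have
$$\sigma(b)V = V\pi(b), \qquad b \in \B.$$
In particular $V^*\sigma(\A)'V \subseteq \pi(\B)'$. We write $0 \leq \Psi \leq \Phi$ when $\Psi$ and $\Phi - \Psi$ are completely positive. By \cite[Theorem 1.4.2]{A}, these $\Psi$ are exactly the maps $V^*t\sigma(\cdot)V$ with $t \in \sigma(\A)'$ and $0 \leq t \leq 1$.

\begin{lemma} \label{T:rich}
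Each pure state of $\B$ has a unique extension to a state of $\A$, and this extension is pure. Each irreducible representation of $\A$ is irreducible on $\B$.
\end{lemma}

\begin{proof}
The extensions of a pure state form a closed face of the state space. Its extreme points are pure states that agree on $\B$, so there is only one. Next let $\sigma$ be irreducible, and suppose $p \in \sigma(\B)'$ is a nontrivial projection. If $\xi$ is a unit vector with $p\xi \neq 0 \neq (1-p)\xi$, then $\xi$ and $(2p-1)\xi$ define distinct pure states that agree on $\B$.
\end{proof}

\begin{lemma} \label{T:disint} ${}$
\begin{enumerate}
\item If $\pi$ is a representation of $\B$ and $\D$ is a masa of $\pi(\B)'$, then exactly one element of $\E(\pi)$ takes values in $\D'$. It is a representation, which we denote by $\pi_\D$.
\item If $\sigma$ is a representation of $\A$ and $\D$ is a masa of $\sigma(\A)'$, then $\D$ is a masa of $\sigma(\B)'$. Consequently $\sigma = (\sigma|_\B)_\D$.
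\end{enumerate}
\end{lemma}

\begin{proof}
When a representation of a separable $C^*$-algebra is disintegrated over an abelian von Neumann subalgebra of its commutant, almost every component is irreducible if and only if that subalgebra is a masa (\cite[Theorem 8.5.1]{D}).

(1): The Markov--Kakutani theorem, applied to $\U(\D)$, gives $\Phi \in \E(\pi)$ with values in $\D'$. Write $\pi = \int^\oplus \pi_x$ over $\D$. As $\A$ is separable, any such $\Phi$ is a direct integral of positive maps $\Phi_x$ extending $\pi_x$. For almost every $x$ the representation $\pi_x$ is irreducible. By Lemma \ref{T:rich} it then extends to a representation of $\A$ on the same space: extend one of its vector states and apply the GNS construction. Since all vector states of $\pi_x$ extend uniquely, $\Phi_x$ is this representation.

(2): Write $\sigma = \int^\oplus \sigma_x$ over $\D$. Almost every $\sigma_x$ is irreducible, hence irreducible on $\B$.
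\end{proof}

\begin{proposition} \label{T:reduce}
Suppose that $\E(\pi)$ is a singleton whenever $\pi(\B)'$ is a properly infinite factor not of type I. Then $\B = \A$.
\end{proposition}

\begin{proof}
First, $\E(\pi)$ is a singleton for every factor representation $\pi$. If $\pi$ is not type I, use the injection $\Phi \mapsto \Phi \otimes 1$ of $\E(\pi)$ into $\E(\pi \otimes 1_{\ell^2})$. If $\pi = \pi_0 \otimes 1$ with $\pi_0$ irreducible, each unit vector $\xi \otimes \eta$ gives a pure state of $\B$. So $\omega_{\xi \otimes \eta} \circ \Phi$ does not depend on $\Phi \in \E(\pi)$, and we polarize in $\xi$ and in $\eta$. In either case the unique extension is fixed by $\U(\pi(\B)')$, so its values lie in $\pi(\B)''$.

Now let $\sigma$ be a representation of $\A$. The center of $\sigma(\B)''$ lies in every masa of $\sigma(\B)'$, hence in $\sigma(\A)'$ by Lemma \ref{T:disint}(2). Write $\sigma = \int^\oplus \sigma_x$ over this center. Then almost every $\sigma_x|_\B$ is a factor representation, and $\sigma(\B)'' = \int^\oplus \sigma_x(\B)''$ (\cite[Theorem 8.4.1]{D}). By the previous paragraph $\sigma(\A) \subseteq \sigma(\B)''$. Every element of $\A^*$ has the form $\omega_{\xi,\eta} \circ \sigma$ for some $\sigma$, so no nonzero one annihilates $\B$.
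\end{proof}

We will twice need the following fact, which goes back to Bures (\cite{B}).

\begin{lemma} \label{T:bures}
Let $\N$ be a von Neumann algebra on $\kH$ and $\xi, \eta \in \kH$. There is a contraction $t \in \N'$ with $\|t\xi - \eta\|^2 \leq \|(\omega_\xi - \omega_\eta)|_\N\|$.
\end{lemma}

\begin{proof}
Let $\xi_0, \eta_0$ represent the two functionals in the positive cone of the standard form $L^2(\N)$. Then $\|\xi_0 - \eta_0\|^2 \leq \|(\omega_\xi - \omega_\eta)|_\N\|$ (\cite[Lemma 2.10]{H1}). There are $\N$-linear partial isometries $v, w : L^2(\N) \to \kH$ with $v^*\xi = \xi_0$ and $w\eta_0 = \eta$. Take $t = wv^*$.
\end{proof}

\section{The extensions as a dynamical system} \label{S:flow}

\textit{Until Theorem \ref{T:main} we fix a representation $\pi$ of $\B$ on $\h$ whose commutant $\M = \pi(\B)'$ is a properly infinite factor not of type I, and we write $\E = \E(\pi)$.} We first show that $\E$ has no proper nonempty closed convex subset invariant under $\U(\M)$.

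\begin{proposition} \label{T:irr}
For every $\Psi \in \E$, the convex hull of $\{u^*\Psi u \mid u \in \U(\M)\}$ is dense in $\E$.
\end{proposition}

\begin{proof}
Let $C$ be the closure of this convex hull. Each isometry $v \in \M$ is a strong limit of unitaries (\cite{DM}), so $v^*\Psi v \in C$.

Take $\Phi \in \E$ with dilation $(\sigma, \kH, V)$, and a masa $\D$ of $\sigma(\A)'$. Consider a finite partition of unity $Q = \{q_j\}$ by projections of $\D$, and form the polar decompositions $q_jV = w_jh_j$. Then $h_j \in \M_+$, $\sum h_j^2 = 1$, and $w_j$ intertwines $\pi$ and $\sigma|_\B$. The projections $r_j = q_j - w_jw_j^*$ lie in $\sigma(\B)'$ and satisfy $r_jV = 0$. Choose isometries $s_j \in \M$ with orthogonal ranges, and set
$$\Theta_Q(a) = \sum\nolimits_j \left( w_js_j^*\Psi(a)s_jw_j^* + r_j\sigma(a)r_j \right), \qquad a \in \A.$$
This map belongs to $\E(\sigma|_\B)$, and its values commute with $Q$. Moreover
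$$V^*\Theta_QV = \sum\nolimits_j h_js_j^*\Psi s_jh_j.$$
The right-hand side is the average of $v^*\Psi v$ over the isometries $v = \sum \pm s_jh_j$, so it lies in $C$.

Let $Q$ run through a sequence of successively finer partitions generating $\D$. Any cluster point of the maps $\Theta_Q$ takes values in $\D'$, so it equals $\sigma$ by Lemma \ref{T:disint}. Therefore $\Phi = V^*\sigma V \in C$.
\end{proof}

Next we measure how far an extension is from being pure. Let $F$ be the set of hermitian $f \in \M_*$ with $f(1) = 0$. For $f \in F$ and $\Phi \in \E$, define
$$\iota_f(\Phi) = \max\{f(\Psi(1)) \mid 0 \leq \Psi \leq \Phi\} \geq 0.$$
The pairs $(\Psi, \Phi)$ with $0 \leq \Psi \leq \Phi \in \E$ form a compact convex set on which $f(\Psi(1))$ is continuous and affine. Thus the maximum exists, and $\iota_f$ is \textit{concave} and \textit{upper semicontinuous} on $\E$. Also
\begin{equation} \label{E:equiv}
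\iota_f(u^*\Phi u) = \iota_{f(u^* \cdot \, u)}(\Phi), \qquad u \in \U(\M).
\end{equation}

\begin{proposition} \label{T:impure}
There are $f_1, \dots, f_r \in F$ such that
\begin{equation} \label{E:impure}
\sum\nolimits_{i=1}^r \iota_{f_i}(\Phi) \geq 1 \qquad \text{for all } \Phi \in \E.
\end{equation}
\end{proposition}

\begin{proof}
Let $F_0$ be a countable norm dense subset of $F$ that is closed under multiplication by rational numbers.

\underline{Each $\Phi \in \E$ satisfies $\iota_f(\Phi) \geq 1$ for some $f \in F_0$}: Take a dilation $(\sigma, \kH, V)$ of $\Phi$ and a masa $\D$ of $\sigma(\A)'$. It suffices to find $t \in \D$ with $V^*tV$ not a scalar, since $t$ can then be taken to be a positive contraction. Suppose instead that $V^*tV = \mu(t)1$ for all $t \in \D$, where $\mu$ is a state. For $u \in \U(\M)$, $t, t' \in \D$, and $\xi, \eta \in \h$ we have
$$\langle tVu\xi, t'Vu\eta \rangle = \mu(t'^*t)\langle \xi, \eta \rangle = \langle tV\xi, t'V\eta \rangle.$$
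So $tV\xi \mapsto tVu\xi$ defines an isometry of the closed span of $\D V\h$, a subspace that reduces both $\D$ and $\sigma(\B)$. Extend it by zero to an operator $\tilde u$ on $\kH$. Then $\tilde u$ commutes with $\D$ and $\sigma(\B)$, so $\tilde u \in \D$ by Lemma \ref{T:disint}(2). This makes $u = V^*\tilde uV$ a scalar for every $u \in \U(\M)$, which is absurd.

\underline{Finitely many functionals suffice}: By compactness and Zorn's lemma, $\E$ contains a minimal nonempty closed $\U(\M)$-invariant subset $X$. The countably many closed sets $\{\Phi \in X \mid \iota_f(\Phi) \geq 1\}$, $f \in F_0$, cover $X$. By the Baire category theorem one of them contains a nonempty relatively open subset $W$ of $X$. The translates of $W$ cover $X$ by minimality, so finitely many of them do. From \eqref{E:equiv} we obtain $f_1, \dots, f_r \in F$ such that $\sum \iota_{f_i} \geq 1$ on $X$.

The set where this inequality holds is closed and convex. By Proposition \ref{T:irr} it is all of $\E$.
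\end{proof}

\section{Disjoint extensions and norm separability} \label{S:disj}

In this section we play \eqref{E:impure} against a paving property of normal functionals. This is where we use that $\M$ is not type I.

\begin{lemma} \label{T:pave}
For $f_1, \dots, f_r \in F$ and $\varepsilon > 0$, there are finitely many $m_j \in \M$ with $\sum_j m_j^*m_j = 1$ and
$$\sum\nolimits_j \|f_i(m_j^* \cdot m_j)\| < \varepsilon, \qquad i = 1, \dots, r.$$
\end{lemma}

\begin{proof}
Put $\M$ in standard form on a Hilbert space $\lH$, with cyclic and separating unit vector $\xi$. Its commutant $\N$ on $\lH$ is also a factor not of type I. Set $\varphi = \omega_\xi|_\N$.

If $\sum m_j^*m_j = 1$ and the $x_j$ are contractions, then $\sum m_j^*x_jm_j$ is a contraction. Hence $\sum_j \|g(m_j^* \cdot m_j)\| \leq \|g\|$ for all $g \in \M_*$, and we are free to perturb the $f_i$ in norm. The functionals $\omega_{y\xi,\xi}$ with $y = y^* \in \N$ are dense in the hermitian part of $\M_*$, by the Hahn--Banach theorem. So we assume that $f_i = \omega_{y_i\xi,\xi}$, where $y_i = y_i^* \in \N$ and $\varphi(y_i) = 0$. Call a normal state on $\N$ \textit{good} if its support $e$ satisfies $\|ey_ie\| \leq \varepsilon/2$ for all $i$.

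\underline{$\varphi$ is a norm limit of convex combinations of good states}: Otherwise there are $y = y^* \in \N$ and $\gamma > 0$ with $\rho(y) \geq \varphi(y) + \gamma$ for every good $\rho$. As a $C^*$-algebra $\N$ is prime and antiliminal, so its pure states are weak* dense in its state space (\cite[Lemma 11.2.4]{D}). Choose a pure state $\chi$ close to $\varphi$ at $y, y_1, \dots, y_r$. By excision (\cite[Proposition 2.2]{AAP}) there is a positive norm one $h \in \N$ making $\|h(x - \chi(x)1)h\|$ as small as we like for each of these elements $x$. The spectral projection $e$ of $h$ for $[\frac12, 1]$ is nonzero, and
$$\|e(x - \chi(x)1)e\| \leq 4\|h(x - \chi(x)1)h\|.$$
So we can arrange that $\|ey_ie\| \leq \varepsilon/2$ for all $i$ and $\|eye - \varphi(y)e\| < \gamma$. Any normal state supported under $e$ gives a contradiction.

\underline{Construction of the $m_j$}: Fix $0 < \delta < 1$. Choose positive multiples $\rho_1, \dots, \rho_n$ of good states whose sum is a state within $\delta^2$ of $\varphi$. Write $\rho_j = \omega_{\eta_j}|_\N$ with $\eta_j \in \lH$, so that the support $e_j$ of $\rho_j$ fixes $\eta_j$. Apply Lemma \ref{T:bures} to the diagonal action of $\N$ on $\lH^n$ and the vectors $(\xi, 0, \dots, 0)$ and $(\eta_1, \dots, \eta_n)$. The first column of the resulting contraction in $\mathbb{M}_n(\M)$ consists of elements $m_1, \dots, m_n$ with
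$$\sum\nolimits_{j=1}^n m_j^*m_j \leq 1, \qquad \sum\nolimits_{j=1}^n \|m_j\xi - \eta_j\|^2 \leq \delta^2.$$
Set $m_0 = (1 - \sum_{j=1}^n m_j^*m_j)^{1/2}$ and $\eta_0 = 0$. Then $\|m_0\xi\|^2 \leq 1 - (1-\delta)^2 \leq 2\delta$, so the unit vectors $(m_j\xi)_j$ and $(\eta_j)_j$ of $\lH^{n+1}$ are within $\sqrt{3\delta}$ of each other. For any contractions $x_0, \dots, x_n \in \M$,
\begin{align*}
\Big| \sum_{j=0}^n f_i(m_j^*x_jm_j) \Big| = \Big| \sum_{j=0}^n \langle x_jy_im_j\xi, m_j\xi \rangle \Big| &\leq \sum_{j=1}^n |\langle x_je_jy_ie_j\eta_j, \eta_j \rangle| + 2\|y_i\|\sqrt{3\delta} \\ &\leq \varepsilon/2 + 2\|y_i\|\sqrt{3\delta}.
\end{align*}
This is less than $\varepsilon$ when $\delta$ is small.
\end{proof}

Each $\Phi \in \E$ has a normal extension $\bar\Phi$ to $\A^{**}$. Let $c(\Phi) \in \A^{**}$ be the central cover of its minimal dilation. Thus for a central projection $c$, we have $\bar\Phi(c) = 0$ if and only if $c \perp c(\Phi)$. Elements of $\E$ are \textit{disjoint} if their minimal dilations are, i.e., if their central covers are orthogonal.

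\begin{proposition} \label{T:sep} ${}$
\begin{enumerate}
\item There is $n \in \mathbb{N}$ such that $\E$ does not contain $n$ pairwise disjoint elements.
\item The functionals $\omega_{\xi,\eta} \circ \Phi$, for $\Phi \in \E$ and $\xi, \eta \in \h$, lie in a norm separable subspace of $\A^*$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1): Take $f_1, \dots, f_r$ from Proposition \ref{T:impure}, and let $m_1, \dots, m_n$ be given by Lemma \ref{T:pave} with $\varepsilon = 1/r$. Suppose that $\Phi_1, \dots, \Phi_n \in \E$ are pairwise disjoint, with minimal dilations $(\sigma_j, \kH_j, V_j)$. The map $\Phi = \sum m_j^*\Phi_jm_j$ belongs to $\E$. It is dilated by $\bigoplus \sigma_j$ and the isometry $\xi \mapsto (V_jm_j\xi)_j$. By disjointness, the commutant of this representation is $\bigoplus \sigma_j(\A)'$. So whenever $0 \leq \Psi \leq \Phi$, there are positive contractions $t_j \in \sigma_j(\A)'$ with
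$$\Psi(1) = \sum\nolimits_j m_j^*(V_j^*t_jV_j)m_j.$$
Each $V_j^*t_jV_j$ is a contraction in $\M$. Hence $\iota_{f_i}(\Phi) < 1/r$ for all $i$, contradicting \eqref{E:impure}.

(2): By (1) there is a finite maximal disjoint family $\Phi_1, \dots, \Phi_k$ in $\E$. Set $c = \sum c(\Phi_j)$. The algebra $c\A^{**}$ is separably-acting, so its predual is a norm separable subspace of $\A^*$. It remains to show that $\bar\Phi(1-c) = 0$ for every $\Phi \in \E$.

Define $\Psi(a) = \bar\Phi((1-c)a)$ and $h = \Psi(1)$. As $0 \leq \Psi \leq \Phi$, we have $h \in \M_+$ and $\Psi(b) = h\pi(b)$ for $b \in \B$. Suppose $h \neq 0$. Then $x^*hx$ is a nonzero projection for some $x \in \M$. Because $\M$ is a $\sigma$-finite factor, there is a sequence $(x_l)$ in $\M$ with $\sum x_l^*hx_l = 1$. Now $\Phi' = \sum x_l^*\Psi x_l$ belongs to $\E$, and its normal extension vanishes at $c$. This contradicts the maximality of the family.
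\end{proof}

Say that a sequence $(\Phi_n)$ in $\E$ converges to $\Phi$ \textit{in norm on a subspace} $\h_0 \subseteq \h$ if
$$\|\omega_{\xi,\eta} \circ (\Phi_n - \Phi)\|_{\A^*} \to 0 \qquad \text{for all } \xi, \eta \in \h_0.$$
By boundedness it is enough to check this for $\xi$ and $\eta$ in a total subset of $\h_0$.

\begin{corollary} \label{T:cont}
There is $\Phi_0 \in \E$ such that every sequence converging to $\Phi_0$ in $\E$ converges in norm on $\h$.
\end{corollary}

\begin{proof}
For an orthonormal basis $(\xi_k)$ of $\h$, convergence in norm on $\h$ is given by the metric
$$d(\Phi, \Psi) = \sum\nolimits_{k,l} 2^{-k-l}\|\omega_{\xi_k,\xi_l} \circ (\Phi - \Psi)\|.$$
This is lower semicontinuous, so closed $d$-balls are closed in the compact space $\E$. By Proposition \ref{T:sep}(2), for each $m \in \mathbb{N}$ countably many closed $d$-balls of radius $1/m$ cover $\E$. By the Baire category theorem, the union $O_m$ of their interiors in $\E$ is dense and $\bigcap O_m$ is nonempty. Any $\Phi_0 \in \bigcap O_m$ has neighborhoods of arbitrarily small $d$-diameter.
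\end{proof}

\section{The Stone--Weierstrass theorem} \label{S:main}

We will transfer the continuity at $\Phi_0$ to the representation $\pi_\D$ attached to a well-chosen masa. The masa comes from the following theorem, which we quote.

\begin{theorem} \label{T:masa} $($\cite{C, P1, H2, O2}$)$
Every factor $\N$ with separable predual has a masa $\D$ and a faithful normal state $\omega$ such that $\omega(zxz^*) = \omega(x)$ for all $z \in \U(\D)$ and $x \in \N$.
\end{theorem}

In other words, $\N$ has a masa that is the range of a faithful normal conditional expectation. For factors not of type $\text{III}_1$ this is classical (\cite{C, P1}). For type $\text{III}_1$, Haagerup showed that triviality of the bicentralizer gives a faithful normal state whose centralizer is an irreducible subfactor (\cite[Theorem 3.1]{H2}), and by \cite{P1} such a centralizer contains a masa of $\N$. Triviality of the bicentralizer for all $\text{III}_1$ factors with separable predual was established recently; a proof is in \cite{O2}.

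\begin{lemma} \label{T:transfer}
Let $\D$ be a masa of $\M$ and $\sigma = \pi_\D$. There is a nonzero projection $e \in \D$ such that every sequence converging to $\sigma$ in $\E$ converges in norm on $e\h$.
\end{lemma}

\begin{proof}
Take $\Phi_0$ from Corollary \ref{T:cont}, with minimal dilation $(\sigma_0, \kH, V)$. Let $I$ be the space of bounded operators $w : \kH \to \h$ that intertwine $\sigma_0$ and $\sigma$. Note that $wV \in \M$ for $w \in I$. Define $e$ to be the projection onto the closed span of $IV\h$. This subspace is invariant under $\pi(\B)$ and under $\sigma(\A)' \supseteq \D$, so $e \in \M \cap \D' = \D$.

\underline{$e \neq 0$}: Any convex combination $\Phi$ of maps $u^*\sigma u$, $u \in \U(\M)$, satisfies $\bar\Phi(c(\sigma)) = 1$. By Proposition \ref{T:irr} a sequence of these converges to $\Phi_0$. The convergence is in norm on $\h$, so $\bar\Phi_0(c(\sigma)) = 1$. Thus $\sigma_0$ and $\sigma$ are not disjoint, and there is a nonzero $w \in I$. By minimality of the dilation, $wV \neq 0$.

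\underline{Convergence in norm}: For a contraction $w \in I$ and $\Phi \in \E$, set
$$\Phi^w(a) = V^*w^*\Phi(a)wV + V^*(1 - w^*w)\sigma_0(a)V, \qquad a \in \A.$$
This is completely positive because $1 - w^*w$ is a positive element of $\sigma_0(\A)'$. Also
$$\Phi^w - \Phi_0 = (wV)^*(\Phi - \sigma)(wV),$$
which vanishes on $\B$, so $\Phi^w \in \E$. If $\Phi_n \to \sigma$ in $\E$, then $\Phi_n^w \to \Phi_0$, necessarily in norm on $\h$. This says that
$$\|\omega_{wV\xi, w'V\eta} \circ (\Phi_n - \sigma)\| \to 0, \qquad \xi, \eta \in \h,$$
when $w' = w$. Scaling and polarization give the same for all $w, w' \in I$.
\end{proof}

\begin{proposition} \label{T:point}
The set $\E$ is a singleton.
\end{proposition}

\begin{proof}
Choose $\D \subseteq \M$ and $\omega$ as in Theorem \ref{T:masa}. Set $\sigma = \pi_\D$ and $\PP = \sigma(\A)'$, so that $\D \subseteq \PP \subseteq \M$, and take $e \in \D$ from Lemma \ref{T:transfer}. We claim that $ue \in \PP$ for every $u \in \U(\M)$.

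Let $Y = \{(uz)^*\sigma(uz) \mid z \in \U(\D)\}$. The closed convex hull of $Y$ is invariant under the abelian group $\U(\D)$, so it contains a fixed point. By Lemma \ref{T:disint}(1) that point is $\sigma$. A representation is extreme among unital completely positive maps, so Milman's converse to the Krein--Milman theorem puts $\sigma$ in the closure of $Y$. Choose $z_n \in \U(\D)$ with $(uz_n)^*\sigma(uz_n) \to \sigma$. This convergence is in norm on $e\h$.

Take $\eta_1, \dots, \eta_k \in e\h$. The vectors $(uz_n\eta_l)_l$ and $(\eta_l)_l$ of $\h^k$ then define functionals on $\mathbb{M}_k(\sigma(\A)'')$ whose difference tends to zero in norm. The commutant of this algebra is $\PP$, acting diagonally. So Lemma \ref{T:bures} supplies contractions $t_n \in \PP$ with $(uz_n - t_n)\eta_l \to 0$ for each $l$.

Write $\|x\|_\omega = \omega(x^*x)^{1/2}$. As $\omega$ is a countable sum of vector functionals, we have shown that $\|(uz - t)e\|_\omega$ can be made arbitrarily small with $z \in \U(\D)$ and $t$ a contraction in $\PP$. Since $z$ commutes with $e$ and preserves $\omega$,
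$$\|ue - tz^*e\|_\omega = \|(uz - t)ez^*\|_\omega = \|(uz - t)e\|_\omega.$$
Here $tz^*e$ is a contraction in $\PP$, and $\|\cdot\|_\omega$ induces the strong topology on the unit ball of $\M$. This proves the claim.

It follows that $\M e \subseteq \PP$, and so $\M e\M \subseteq \PP$. Because $\M$ is a factor and $e \neq 0$, we conclude that $\PP = \M$. Thus $\sigma$ is fixed by $\U(\M)$, and Proposition \ref{T:irr} gives $\E = \{\sigma\}$.
\end{proof}

We now drop all standing assumptions.

\begin{theorem} \label{T:main}
Let $\A$ be a $C^*$-algebra and $\B \subseteq \A$ a separable $C^*$-subalgebra that separates $P(\A) \cup \{0\}$. Then $\B = \A$.
\end{theorem}

\begin{proof}
Adjoin a new unit to $\A$, and the same unit to $\B$. The pure states of the larger algebra correspond to $P(\A) \cup \{0\}$. So we may assume that $\B$ contains the unit of $\A$ and separates $P(\A)$.

Take $a \in \A$. Distinct pure states of the separable algebra $C^*(\B, a)$ extend to distinct pure states of $\A$, so they are separated by $\B$. Propositions \ref{T:reduce} and \ref{T:point} give $C^*(\B, a) = \B$.
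\end{proof}

Let $z_{\text{at}}$ be the supremum of the minimal projections of $\A^{**}$, so that $z_{\text{at}}\A^{**}$ is the atomic summand. In the next statement no unit is adjoined when generating an algebra.

\begin{corollary} \label{T:gen}
For a countable subset $S$ of a $C^*$-algebra $\A$, the following are equivalent:
\begin{enumerate}
\item $S$ generates $\A$ as a $C^*$-algebra;
\item $S$ generates $\A^{**}$ as a $\sigma$-weakly closed *-algebra;
\item $z_{\textnormal{at}}S$ generates $z_{\textnormal{at}}\A^{**}$ as a $\sigma$-weakly closed *-algebra.
\end{enumerate}
\end{corollary}

\begin{proof}
Clearly (1) $\Rightarrow$ (2) $\Rightarrow$ (3). The elements of $P(\A) \cup \{0\}$ are distinct normal functionals on $z_{\text{at}}\A^{**}$. Under (3) they are therefore separated by $C^*(S)$, and Theorem \ref{T:main} gives (1).
\end{proof}

\begin{remark}
For a single element, Theorem \ref{T:main} becomes a statement in operator theory: $a$ generates $\A$ if and only if the nonzero irreducible representations of $\A$ send $a$ to nonzero irreducible operators, and inequivalent ones send it to unitarily inequivalent operators. Indeed, under these conditions no pure state vanishes on $C^*(a)$. If two pure states agree on $C^*(a)$, their GNS representations are equivalent on $C^*(a)$, hence on $\A$. They are then vector states of one representation that is irreducible on $C^*(a)$, so they are equal.
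\end{remark}

\section{The decomposability number of a double dual} \label{S:HN}

We turn to Question \ref{Q:HN}. Its open cases are all nonseparable, so Theorem \ref{T:main} cannot simply be substituted into Sherman's argument for abelian algebras. Instead we use extreme extensions of states. The following lemma is a noncommutative version of an observation of Douglas about extremal measures (\cite{Do}).

Given an infinite cardinal $\lambda$, call a projection $p \in \A^{**}$ \textit{$\lambda$-small} if $\dens((p\A^{**}p)_*) \leq \lambda$. This property passes to subprojections and to equivalent projections. Write $s(\rho) \in \A^{**}$ for the support of a state $\rho$.

\begin{lemma} \label{T:douglas}
Let $\B \subseteq \A$ be any unital inclusion of $C^*$-algebras with $\dens(\B) \leq \lambda$. If a state $\rho$ of $\A$ is extreme among the states extending $\rho|_\B$, then $s(\rho)$ is $\lambda$-small.
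\end{lemma}

\begin{proof}
Set $s = s(\rho)$. Represent $\N = s\A^{**}s$ by the GNS construction for $\rho$, with cyclic and separating vector $\xi$. For $t \in \N'$, define $\rho_t(a) = \langle t\,sas\,\xi, \xi \rangle$. Suppose that $t$ is a self-adjoint contraction and $\rho_t|_\B = 0$. Then $\rho \pm \rho_t$ are states extending $\rho|_\B$. So $\rho_t$ vanishes on $\A$, hence on $\A^{**}$, and $t = 0$.

Passing to real and imaginary parts, we see that the normal functionals $t \mapsto \rho_t(b)$, $b \in \B$, separate $\N'$. They are therefore norm dense in $(\N')_*$, which gives $\dens((\N')_*) \leq \lambda$. Finally, $\N'$ is anti-isomorphic to $\N$.
\end{proof}

\begin{theorem} \label{T:HN}
Every infinite-dimensional $C^*$-algebra $\A$ satisfies $\dec(\A^{**}) = \dens(\A^*)$.
\end{theorem}

\begin{proof}
Two states have orthogonal supports if and only if they are at distance 2, which gives the relation ``$\leq$." Adjoining a unit changes neither side, so assume that $\A$ is unital. Set $\lambda = \dec(\A^{**})$, an infinite cardinal. Let $\{p_i\}$ be a maximal orthogonal family of nonzero $\lambda$-small projections. It has at most $\lambda$ members.

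\underline{$\sum p_i = 1$}: If not, take a state $\psi$ supported under $1 - \sum p_i$. No nonzero subprojection of $s(\psi)$ is $\lambda$-small. Since nonorthogonal projections have equivalent nonzero subprojections, $s(\psi)$ is orthogonal to every $\lambda$-small projection.

We choose states $\rho_\alpha$ and countable subsets $S_\alpha$ of the unit ball of $\A$, for $\alpha < \lambda^+$, by transfinite recursion. At stage $\alpha$, the unital $C^*$-algebra $\B_\alpha$ generated by $\bigcup_{\beta < \alpha} S_\beta$ has density character at most $\lambda$. Let $\rho_\alpha$ be an extreme point of the compact convex set of states extending $\psi|_{\B_\alpha}$. Its support is $\lambda$-small by Lemma \ref{T:douglas}, so $\|\rho_\alpha - \psi\| = 2$. Choose $S_\alpha$ with $\sup_{a \in S_\alpha} |\rho_\alpha(a) - \psi(a)| = 2$.

If $\beta < \alpha$, then $\rho_\alpha$ agrees with $\psi$ on $S_\beta$, so $\|\rho_\alpha - \rho_\beta\| = 2$. The supports $s(\rho_\alpha)$ are thus $\lambda^+$ pairwise orthogonal nonzero projections, a contradiction.

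\underline{$\dens(\A^*) \leq \lambda$}: Regard $\A^*$ as a bimodule over $\A^{**}$. The subspaces $p_i\A^*p_j$ have norm dense span, so it is enough to bound the density character of each. When $i = j$, this subspace is the predual of $p_i\A^{**}p_i$. In general, comparison theory gives a central projection $c$ with $cp_i \precsim cp_j$ and $(1-c)p_j \precsim (1-c)p_i$. Multiplication by the corresponding partial isometries embeds $cp_i\A^*p_j$ isometrically in $p_j\A^*p_j$, and $(1-c)p_i\A^*p_j$ isometrically in $p_i\A^*p_i$.
\end{proof}

\begin{corollary}
An infinite-dimensional $C^*$-algebra $\A$ is generated by at most $\dec(\A^{**})$ elements, and $|\A^*| = \dec(\A^{**})^{\aleph_0}$.
\end{corollary}

\begin{proof}
We have $\dens(\A) \leq \dens(\A^*)$, as for any Banach space, and $|\A^*| = \dens(\A^*)^{\aleph_0}$ (see \cite[Theorem 2.1(2)]{Sh}). Now apply Theorem \ref{T:HN}.
\end{proof}

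\end{document}
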